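# The Wasserstein space determines the underlying metric space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two complete separable metric spaces with isometric $p$-Wasserstein spaces are isometric, for every $p\ge1$. This answers a question of Bertrand and Kloeckner. More precisely, every isometry between Wasserstein spaces preserves Dirac masses, unless the base is a compact interval with the metric $|s-t|^{1/p}$. We also characterize the isometrically rigid Wasserstein spaces over all base spaces when $p=1$, and over all bounded or proper base spaces when $p>1$.

## 1. Introduction

Fix $1\le p<\infty$. Base spaces are nonempty, complete and separable, and isometries are bijective. Let $\mathcal W_p(X)$ be the space of probability measures on $X$ with finite $p$-th moment, with the Wasserstein distance $W_p$. It is *rigid* if each of its isometries is the push-forward by an isometry of $X$. There are two basic questions.

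**Recovery: does $\mathcal W_p(X)$ determine $X$?** Bertrand and Kloeckner [BK] raised this question and answered it for $p=2$ and locally compact, geodesically complete spaces. Lenze [L] treated $p=2$ and complete Riemannian manifolds. Balogh, Ströher, Titkos and Virosztek [BSTV3] proved recovery for a Gromov–Hausdorff generic compact space, and record the general question as open. Ströher [S] treated compact subsets of $\mathbb R$ for $p>1$.

**Rigidity: for which $X$ is $\mathcal W_p(X)$ rigid?** Two obstructions are known.

* Call $X$ a *$p$-interval* if $(X,d^p)$ is isometric to $[0,L]$ for some $L>0$. Exchanging distribution and quantile functions then gives an isometry that splits Dirac masses [GTV1, GTV2].
* Say that $X$ *splits a line* if it is isometric to a product $\mathbb R\times X'$ with $d((s,x),(t,y))^p=|s-t|^2+d'(x,y)^p$. Measures can then be reflected about their mean in the first coordinate [K, CGKS].

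For $p=2$, Lenze [L] proved that splitting a line is the only obstruction among Riemannian manifolds. Rigidity is also known in the following cases, among others:

* $p=1$ and spaces with strict triangle inequality [GTV2];
* $p\ne2$ and Hilbert spaces [GTV2] or sufficiently smooth norms on $\mathbb R^n$ [BSTV2];
* $p=2$ and geodesically complete, negatively curved Hadamard spaces [BK];
* generic compact spaces [BSTV3];
* compact subsets of $\mathbb R$, when $p>1$ is not an even integer [S].

### Results

**Theorem A.** *Let $\Phi:\mathcal W_p(X)\to\mathcal W_p(Y)$ be an isometry. Either $\Phi$ maps the Dirac masses onto the Dirac masses, or $X$ and $Y$ are $p$-intervals of the same length. In both cases $X$ and $Y$ are isometric.*

**Theorem B.** *Suppose that $p=1$, or that $X$ is bounded, or that $X$ is proper. Then $\mathcal W_p(X)$ is rigid if and only if $X$ is not a $p$-interval and does not split a line.*

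Splitting a line forces $p\ge2$, and it forces $p=2$ if $X$ is geodesic. Thus $\mathcal W_1(X)$ is rigid for every $X$ other than a compact interval. For $p\ne1,2$, the space $\mathcal W_p(X)$ is rigid for every proper geodesic $X$. Lenze's criterion extends to all proper geodesic spaces. We do not prove Theorem B when $p>1$ and $X$ is neither bounded nor proper; Theorem A has no such restriction.

**A correction.** Theorem A contradicts [BSTV1, Theorem 1.1]. That theorem asserts that the interval isometry, applied fibrewise, gives an isometry over $[0,1]\times Z$ with cost $|s-t|+d^p$, for perfect $Z$. This map is in fact not an isometry. It sends
$$\tfrac12\delta_{(0,z)}+\tfrac12\delta_{(1,z)}\mapsto\delta_{(1/2,z)},\qquad \tfrac12\delta_{(0,z)}+\tfrac12\delta_{(1,z')}\mapsto\tfrac12\delta_{(1,z)}+\tfrac12\delta_{(0,z')}\quad(z'\neq z).$$
The transport cost between these two measures changes from $\frac12d(z,z')^p$ to $\frac12+\frac12d(z,z')^p$.

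### Method

One step (Lemma 5) echoes an idea of Cúth, Doucha and Titkos [CDT] for linear isometries of Lipschitz-free spaces. They recognize the extreme molecules $(\delta_a-\delta_b)/d(a,b)$ from the norm, regard them as edges of a graph, and use its cycles to recover the vertices.

Wasserstein isometries need not be affine, and geodesic spaces have no extreme molecules. Our main tool is the convexity of $W_p^p$. Rerouting a transport plan around a 4-cycle recovers the Dirac masses (Proposition 4). For $p=1$, an edge of a nondegenerate 3-cycle cannot be moved (Lemma 5), and the general case of Theorem B is built on this.

## 2. Preliminaries

Write $c=d^p$, $c_x=c(x,\cdot)$, $T=W_p^p$ and $T_\nu=T(\nu,\cdot)$. We identify points with Dirac masses, and $o$ denotes a base point. We use the following standard facts [V, Chapters 4–6].

* Optimal plans exist and have $c$-cyclically monotone support.
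* A plan dominated by a multiple of an optimal plan is optimal.
* Finitely supported measures are dense.
* $T$ is jointly convex, and $T_x$ is affine for $x\in X$.

The triangle inequality for $W_p$ gives, for every $\varepsilon>0$,
$$|T(\mu,\rho)-T(\nu,\rho)|\le\varepsilon T(\nu,\rho)+C_\varepsilon T(\mu,\nu).\tag{1}$$

A function on $X$ or $\mathcal W_p(X)$ is *admissible* if it is continuous and $O(1+T_o)$. It is *coercive* if it is at least $\eta T_o-C$ for some $\eta>0$. Neither notion depends on $o$. We identify an admissible $f$ on $X$ with the affine function $f(\mu)=\int f\,d\mu$. By density, every admissible affine function has this form, and every admissible concave $g$ satisfies $g(\mu)\ge\int g(x)\,d\mu(x)$.

Put $\pi_{ab}=c_a-c_b$. For $k\in\mathbb R$,
$$\int\min(\pi_{ab},k)\,d\mu=\min_{0\le t\le1}\big[T(\mu,(1-t)\delta_a+t\delta_b)+tk\big]-T(\mu,b).\tag{2}$$
As $k$ varies, these integrals determine the law of $\pi_{ab}$ under $\mu$.

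Write $\mu\perp\nu$ if the product plan is optimal. By cyclical monotonicity, this holds exactly when $\pi_{ab}$ is constant on $\operatorname{supp}\mu$ for all $a,b\in\operatorname{supp}\nu$. In particular, $\mu\perp\mu$ holds only for Dirac masses.

Minimizers need not exist, so we use a substitute for their uniqueness, in the spirit of Krivine–Maurey types. A function on a metric space, bounded below, is *tame* if the distance to each fixed point converges along every minimizing sequence. Interlacing two sequences shows that the limit does not depend on the sequence. Tameness passes to subsets on which the infimum is unchanged.

**Lemma 1.** *Let $\beta>0$, and let $g$ be admissible and affine with $\beta T_o+g$ coercive. Put $G_\mu=\beta T_\mu+g$.*

*(i) The function $u\mapsto\inf G_u$ is admissible on $X$, and $\inf G_\mu=\int\inf G_u\,d\mu(u)$.*

*(ii) If $G_u|_X$ is tame for $\mu$-almost every $u$, then $G_\mu$ is tame on $\mathcal W_p(X)$.*

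*Proof.* By (1), there are $\eta,C>0$ with
$$G_u\ge\eta T_o-C(1+c(o,u)).\tag{3}$$
So, locally in $u$, the infimum can be taken over a fixed bounded subset of $X$, and admissibility follows. Integration against an optimal plan gives "$\ge$" in (i). For "$\le$", push $\mu$ forward by a countably valued Borel map $q$ with $G_u(q(u))\le\inf G_u+\varepsilon$. The image has finite $p$-th moment by (3).

For (ii), let $(\rho_n)$ be a minimizing sequence for $G_\mu$. Take random variables $U\sim\mu$ and $R_n\sim\rho_n$ such that each pair $(U,R_n)$ is optimally coupled. By (i), $G_U(R_n)\to\inf G_U$ in $L^1$. By (3), the variables $c(o,R_n)$ are uniformly integrable.

Every subsequence has a further subsequence along which $R_n$ is almost surely minimizing for $G_U$. Hence $c(R_n,x)$ converges in $L^1$ for every $x\in X$. If $\nu$ has finite support $F$, then
$$|T(\rho_n,\nu)-T(\rho_m,\nu)|\le\mathbb E\max_{x\in F}|c(R_n,x)-c(R_m,x)|\to0 .$$
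By density, $W_p(\rho_n,\nu)$ converges for every $\nu$. ∎

## 3. Proof of Theorem A

Use $\Phi$ to identify the two Wasserstein spaces with one metric space $K$. Then $X$ and $Y$ are closed subsets of $K$. Each $\mu\in K$ is represented by a measure $\mu^X$ on $X$ and a measure $\mu^Y$ on $Y$.

Thus $K$ has two convex structures, and we speak of $X$-affine functions, $Y$-concave functions, and so on. The cost $T$ is jointly convex for both structures. Convex combinations of elements of $K$ written with $+$ refer to the $X$-structure.

Let $E=X\cap Y$. For $\lambda\in\mathcal W_p(E)$, define $\lambda_X,\lambda_Y\in K$ by $(\lambda_X)^X=\lambda=(\lambda_Y)^Y$.

**Lemma 2.** *For $x\in X$ and $y\in Y$, the measures $x^Y$ and $y^X$ are supported in $E$.*

*Proof.* By symmetry, it suffices to show that each $y\in\operatorname{supp}x^Y$ lies in $X$.

Let $w,w'\in Y$ and $m=\frac12w+\frac12w'$. The function $g=\frac12(T_w+T_{w'})-T_m$ is nonnegative and $Y$-concave, and $g(x)=0$. Hence $\int g\,dx^Y=0$, so $g(y)=0$. That is,
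$$T(m,y)=\tfrac12T(w,y)+\tfrac12T(w',y).\tag{4}$$

Let $f$ be a Borel function on $X$ with $|f|\le1$ and $\int f\,dy^X=0$. Define $y_s\in K$ by $y_s^X=(1+sf)y^X$ for $|s|\le1$. Let $D^-(\mu)\le D^+(\mu)$ be the one-sided derivatives at $0$ of the convex function $s\mapsto T(\mu,y_s)$.

The function $D^+$ is upper semicontinuous, being an infimum of continuous functions. The function $D^-$ is $Y$-concave, being the limit of the $Y$-concave functions $(T_y-T_{y_{-s}})/s$ as $s\downarrow0$.

We claim that $D^+$ is also $Y$-concave. Fix $\mu$ and $0<s<1$. Let $\gamma$ and $\gamma_0$ be optimal plans from $\mu^X$ to $y_s^X$ and to $y^X$, respectively. Define
$$d\gamma'(u,v)=\frac{d\gamma(u,v)}{1+sf(v)}.$$
This is an optimal plan from some measure $\mu_s^X$ to $y^X$, and $\mu_s\to\mu$ as $s\to0$. The measure $\gamma'-\frac12\gamma+\frac12\gamma_0$ is a plan from $\mu_s^X$ to $y_{-s/2}^X$. Therefore
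$$D^-(\mu_s)\ge\frac{T(\mu_s,y)-T(\mu_s,y_{-s/2})}{s/2}\ge\frac{T(\mu,y_s)-T(\mu,y)}{s}\ge D^+(\mu).$$
Now let $\nu$ be a finite $Y$-convex combination of elements $\mu^i$ with weights $t_i$. Let $\nu_s$ be the same combination of the $\mu^i_s$. Then
$$D^+(\nu)\ge\limsup_{s\to0}D^+(\nu_s)\ge\limsup_{s\to0}D^-(\nu_s)\ge\sum_i t_iD^+(\mu^i),$$
which proves the claim.

Concavity, upper semicontinuity and density give $D^+\ge\inf_YD^+$ on $K$. Replacing $f$ by $-f$ gives $D^-\le\sup_YD^-$ on $K$. By (4) and joint convexity,
$$T(w,y)+T(w',y)\le T(w,y_{-s})+T(w',y_s),$$
so $D^-(w)\le D^+(w')$ for all $w,w'\in Y$. Consequently $D^-(\mu)\le D^+(\nu)$ for all $\mu,\nu\in K$.

For $z\in X$ we have $D^\pm(z)=\int c_zf\,dy^X$, so this number does not depend on $z$. Since $f$ was arbitrary, every $\pi_{zz'}$ is constant on $\operatorname{supp}y^X$. Hence $y^X$ is a Dirac mass. ∎

In particular $E\neq\emptyset$, and we take $o\in E$.

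**Lemma 3.** *For $\mu\in K$ and $y\in Y$, we have $\mu^X\perp y^X$ if and only if $w^X\perp y^X$ for every $w\in\operatorname{supp}\mu^Y$. If this holds for all $y\in Y$, then $\mu^Y$ is supported in $E$.*

*Proof.* The function $\int T_a\,dy^X(a)-T_y$ is nonnegative, and it vanishes at $\mu$ exactly when $\mu^X\perp y^X$. It is $Y$-affine by Lemma 2. This proves the first assertion. For the second, take $y=w$. ∎

**Proposition 4.** *If $Y\ne E$, then $X=\{\lambda_Y:\lambda\in\mathcal W_p(E)\}$.*

*Proof.* Lemma 2 gives one inclusion. Suppose that $y\in Y\setminus E$ and that $\mu=\lambda_Y\notin X$. Over $Y$ there is only one plan between $\mu$ and $y$, whereas over $X$ there are many. We detect this difference metrically.

Choose distinct $z,z'\in\operatorname{supp}\mu^X$ and distinct $a,b\in\operatorname{supp}y^X\subset E$, labelled so that $c(z,b)\ge c(z,a)$. Fix $\alpha$ with $\alpha c(a,b)>c(z,b)$, and a dense sequence $(e_k)$ in $E$. For a parameter $\xi\in\ell_1$ and $\sigma,\rho\in K$, put
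$$J_{\sigma,\rho}=T_\sigma+\alpha T_\rho-\alpha T_a+\sum_k\frac{\xi_k\,T_{e_k}}{1+c(o,e_k)},\qquad j(\sigma,\rho)=\inf_KJ_{\sigma,\rho}.$$
By (1), uniformly for $\xi$ in a small ball about $0$,
$$J_{\sigma,\rho}\ge\tfrac12T_o-C\big(1+T(o,\sigma)+T(o,\rho)\big).\tag{5}$$
The last two terms in the definition of $J$ are affine for both structures. So Lemma 1 applies to either index: over $X$ when the other index lies in $X$, and over $Y$ when the other index lies in $Y$. Four applications give
$$\begin{aligned}j(\mu,y)&=\int j(e,y)\,d\lambda(e)=\iint j(e,v)\,d\lambda(e)\,dy^X(v)\\&=\int j(\mu,v)\,dy^X(v)=\iint j(u,v)\,d\mu^X(u)\,dy^X(v).\end{aligned}\tag{6}$$

*Step 1: choice of $\xi$.* Let $\kappa=\lambda+\int u^Y\,d\mu^X(u)$. This is a finite measure on $E$ with finite $p$-th moment. The function $\xi\mapsto\iint j\,d\kappa\,dy^X$ is concave and bounded near $0$, hence continuous.

By Mazur's theorem [P, Theorem 1.20], a continuous concave function on an open convex subset of a separable Banach space is Gâteaux differentiable on a dense set. Choose a differentiability point $\xi$, as small as Step 3 will require.

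By monotone convergence, for $\kappa\otimes y^X$-almost every $(e,v)$, the concave function $j(e,v)$ of the parameter has all its partial derivatives at $\xi$. Fix such a pair. Along a minimizing sequence of $J_{e,v}$, every cluster value of $T_{e_k}/(1+c(o,e_k))$ is a supergradient of $j(e,v)$ in $\xi_k$. Hence each $T_{e_k}$ converges along the sequence.

Since $J_{e,v}$ is affine for both structures, Lemma 2 shows that its infimum over $E$ is $j(e,v)$. Thus $J_{e,v}|_E$ is tame. Lemma 1(ii) over $E$ shows that $J_{e,v}$ is tame on $\{\lambda'_Y:\lambda'\in\mathcal W_p(E)\}$, and hence on its subset $X$. Lemma 1(ii) over $X$ then shows that it is tame on $K$.

Three further applications of Lemma 1(ii) give the following.

* Over $X$: $J_{e,y}$ is tame for $\kappa$-almost every $e$.
* Over $Y$: $J_{\mu,y}$ is tame.
* Over $Y$: $J_{u,v}$ is tame for $\mu^X\otimes y^X$-almost every $(u,v)$.

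For these pairs $(u,v)$ and for $x\in X$, let $\tau_{uv}(x)$ be the limit of $T_x$ along minimizing sequences of $J_{u,v}$.

*Step 2: rerouting.* Let $f,g$ be Borel functions bounded by $1$, with $\int f\,d\mu^X=\int g\,dy^X=0$. Consider the plan
$$\gamma=(1+f(u)g(v))\,\mu^X\otimes y^X.$$
Choose Borel maps $q_n:X\times E\to X$ with $J_{u,v}(q_n(u,v))\le j(u,v)+1/n$, and define $\rho_n\in K$ by $\rho_n^X=(q_n)_\#\gamma$. Then
$$j(\mu,y)\le J_{\mu,y}(\rho_n)\le\int j\,d\gamma+1/n .$$
The same holds with $-f$ in place of $f$. So (6) forces $\int j\,d\gamma=j(\mu,y)$, and $(\rho_n)$ is a minimizing sequence for $J_{\mu,y}$.

Let $F=\{a,b,z,z'\}$, $x,x'\in F$ and $k\in\mathbb Q$. By tameness and (2), the limit of $\int\min(\pi_{xx'},k)\,d\rho_n^X$ does not depend on $\gamma$. Here we use that the functions of $t$ in (2) are equicontinuous, since $(\rho_n)$ is bounded. By (5) and dominated convergence, this limit equals $\int h\,d\gamma$, where
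$$h(u,v)=\min\big(\tau_{uv}(x)-\tau_{uv}(x'),\,k\big).$$
Thus $h$ annihilates all the products $f(u)g(v)$. It is therefore almost everywhere a function of $u$ plus a function of $v$. So for almost every $(u,u',v,v')$, and all $x,x',k$,
$$h(u,v)+h(u',v')=h(u,v')+h(u',v).$$
Varying $k$, we see that $\tau_{uv}(x)-\tau_{uv}(x')$ equals the corresponding number for $(u',v)$ or for $(u,v')$. If two functions on a set are both nonconstant, some pair of points is separated by both. Hence, for almost every $(u,u',v,v')$,
$$\tau_{uv}-\tau_{u'v}\quad\text{or}\quad\tau_{uv}-\tau_{uv'}\quad\text{is constant on }F.\tag{7}$$

*Step 3: contradiction.* Let $(\xi,u,u',v,v')\to(0,z,z',a,b)$ through values for which the functions $\tau$ are defined. Uniformly on bounded sets,
$$J_{u,v}\to T_z,\qquad J_{u',v}\to T_{z'},\qquad J_{u,v'}\to T_z+\alpha(T_b-T_a).$$
By (5), it follows that $\tau_{uv}\to c_z$ and $\tau_{u'v}\to c_{z'}$ on $F$. Comparing with the value of $J_{u,v'}$ at $b$ gives
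$$\limsup\ \alpha\big(\tau_{uv'}(b)-\tau_{uv'}(a)\big)\le c(z,b)-\alpha c(a,b)<0 .$$
But $c_z-c_{z'}$ is nonconstant on $F$, and $c_z(b)-c_z(a)\ge0$. So for sufficiently small $\xi$, (7) fails near $(z,z',a,b)$, on a set of positive measure. ∎

**Proof of Theorem A.** Suppose $X\ne Y$, and by symmetry assume $Y\ne E$. Then $|E|\ge2$ by Lemma 2, and Proposition 4 shows that $X\neq E$. Applying the proposition on both sides gives
$$X=\{\lambda_Y:\lambda\in\mathcal W_p(E)\},\qquad Y=\{\lambda_X:\lambda\in\mathcal W_p(E)\}.\tag{8}$$
If $E=\{a,b\}$, both spaces are $p$-intervals of length $c(a,b)$. It remains to exclude $|E|\ge3$.

First, a measure $\lambda\in\mathcal W_p(E)$ is determined by the numbers $\int c_e\,d\lambda$, $e\in E$. Indeed, suppose $\lambda'$ gives the same numbers, and put $\mu=\frac12\lambda_Y+\frac12\lambda'_Y$. By (8), $\mu^X\perp y^X$ for every $y\in Y$. By Lemma 3 and (8), $\mu\in X$, so $\lambda=\lambda'$. It follows that, for every $\mu\in K$,
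$$\int u^Y\,d\mu^X(u)=\int w^X\,d\mu^Y(w),\tag{9}$$
because $c_e$ has integral $T(e,\mu)$ against both sides.

Now take three distinct points $a,b,e\in E$, with $d(a,b)$ the largest of their distances. Then $\pi_{ab}(a)<\pi_{ab}(e)<\pi_{ab}(b)$. Choose a probability measure $\lambda$ on $\{a,b\}$ with $\int\pi_{ab}\,d\lambda=\pi_{ab}(e)$, and put
$$\mu=\tfrac12\lambda_Y+\tfrac12e\notin X,\qquad y=\tfrac12a+\tfrac12b\in Y.$$
Then $\mu^X\perp y^X$. By Lemma 3 and (9), for $\mu^Y$-almost every $w$, the measure $w^X$ is supported both in a level set of $\pi_{ab}$ and in $\{a,b,e\}$. Hence it is a Dirac mass. So $\mu^Y$ is supported in $E$, and (8) gives $\mu\in X$, a contradiction. ∎

## 4. Edges and triangles

From now on, $\Phi$ is an isometry of $\mathcal W_p(X)$ that fixes every Dirac mass.

Call a nonempty closed set $A\subset X$ *invariant* if $\Phi(\mathcal W_p(A))=\mathcal W_p(A)$. Nonempty intersections of invariant sets are invariant. An *edge* is an invariant set with two points.

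For invariant $A$, let $\mathcal A(A)$ be the vector space of admissible functions $f$ on $A$ with $f(\Phi\mu)=f(\mu)$ for all $\mu\in\mathcal W_p(A)$. It contains the constants and the restrictions of all $c_x$, $x\in X$. We use three facts.

* The set of minimizers of any $f\in\mathcal A(A)$ is invariant if it is nonempty.
* If $f\in\mathcal A(A)$ and $c_o+f$ is coercive, then $\mathcal A(A)$ contains
$$Q_Af(z)=\inf_{q\in A}\,[c(z,q)+f(q)].$$
Indeed, Lemma 1(i) gives $(Q_Af)(\mu)=\inf_{\rho\in\mathcal W_p(A)}[T(\mu,\rho)+f(\rho)]$.
* If $\{a,b\}$ is an edge, then $\Phi$ fixes every measure on it, because such a measure is determined by its distance to $a$. By (2), $\Phi$ preserves the law of $\pi_{ab}$. So nonempty preimages of closed sets under $\pi_{ab}$ are invariant.

**Lemma 5.** *Let $p=1$. If $a,b,q$ satisfy all three triangle inequalities strictly, then $\{a,b\}$ is an edge.*

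*Proof.* Consider probability measures $\mu=\sigma+\varepsilon\delta_a$ and $\nu=\sigma+\varepsilon\delta_b$, where $\sigma$ is supported in $\{a,b,q\}$ and $\sigma\ge\varepsilon\delta_q$. Put $m=\Phi^{-1}(\frac12\Phi\mu+\frac12\Phi\nu)$. By convexity,
$$T(m,\rho)\le\tfrac12T(\mu,\rho)+\tfrac12T(\nu,\rho)\qquad\text{for all }\rho.\tag{10}$$
In particular, $m$ is a metric midpoint of $\mu$ and $\nu$, which are at distance $\varepsilon d(a,b)$.

Glue optimal plans to obtain random variables $U,Z,V$ with laws $\mu,m,\nu$. The quantities
$$d(U,Z)+d(Z,V),\qquad d(b,U)-d(b,V),\qquad d(a,V)-d(a,U)$$
all have mean $\varepsilon d(a,b)$. The first is at least $d(U,V)$ and the other two are at most $d(U,V)$, so all equal $d(U,V)$ almost surely. By strictness, either $U=Z=V$ or $(U,V)=(a,b)$.

Thus $m=\sigma+\varepsilon m'$, where $m'$ is a probability measure on $\{z:d(a,z)+d(z,b)=d(a,b)\}$ with $\int d(a,\cdot)\,dm'=\frac12d(a,b)$.

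Apply (10) to $\rho=\sigma+\varepsilon(\delta_a+\delta_b-\delta_q)$. Bound its left side from below using the 1-Lipschitz function
$$f=\min\{d(a,\cdot)+d(q,b),\ d(b,\cdot)+d(q,a)\}.$$
Since $f(a)=d(q,b)$, $f(b)=d(q,a)$ and $f(q)=f(a)+f(b)$, we get $\int f\,dm'\le\frac12(f(a)+f(b))$.

On the support of $m'$, $f$ is a concave function of $d(a,\cdot)$ with a corner strictly inside $[0,d(a,b)]$. Hence $m'=\frac12(\delta_a+\delta_b)$, and $m=\frac12(\mu+\nu)$.

For each $0<r<1$, the continuous map $\Phi$ therefore preserves midpoints of short subsegments of
$$s\mapsto r\delta_q+(1-r)\big((1-s)\delta_a+s\delta_b\big),$$
so it is affine on this segment. Letting $r\to0$ shows that $\Phi$ fixes every measure on $\{a,b\}$. ∎

**Proposition 6.** *If $p=1$, then $\Phi$ is the identity.*

*Proof.* Let $A$ be the smallest invariant set containing two given points $a\ne b$. By minimality, $\pi_{xx'}$ takes at most two values on $A$ for every edge $\{x,x'\}$. If $A$ contained a strict triangle $x,x',x''$, then $\{x,x'\}$ would be an edge by Lemma 5, and $\pi_{xx'}$ would take three values. So all triangles in $A$ are degenerate.

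By a theorem going back to Menger (see [RR]), such a space either has exactly four points or embeds isometrically in $\mathbb R$.

In the first case, $\mathcal W_1(A)$ is a convex body in a three-dimensional normed space. Isometries of convex bodies are affine by Mankiewicz's theorem [M], so $\Phi$ is the identity on $\mathcal W_1(A)$.

In the second case, the values of $x\mapsto\int|x-z|\,d\mu(z)$ on $A$ determine $\mu\in\mathcal W_1(A)$. Indeed, this function is affine on the complementary intervals of $A$, has slope $\pm1$ on the unbounded ones, and has second derivative $2\mu$. Again $\Phi$ is the identity on $\mathcal W_1(A)$.

Thus every pair is an edge, and $\Phi$ preserves the law of every $\pi_{xy}$. Suppose that $\mu$ is finitely supported and $\omega=\mu-\Phi\mu\ne0$. Then $\omega^+$ has finite support $F$, we have $\omega^-(F)=0$, and every $\pi_{xy}$ has the same law under $\omega^+$ and $\omega^-$.

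Choose $x,x'\in F$ with $d(x,x')=D:=\operatorname{diam}F$. For $y\in\operatorname{supp}\omega^-$, the number $\pi_{xy}(y)=d(x,y)$ is a value of $\pi_{xy}$ on $F$, so $d(x,y)\le D$. Hence $\pi_{xx'}<D$ almost everywhere for $\omega^-$. This contradicts $\pi_{xx'}(x')=D$. So $\Phi$ fixes a dense set. ∎

We transfer this to general $p$ by using chains. Related devices appear in [BSTV3] and [S]. Call $f$ *$c$-Lipschitz* if $|f(x)-f(y)|\le Cc(x,y)$ for some $C$.

**Corollary 7.** *Let $p\geq1$ and let $A$ be invariant. Every $c$-Lipschitz function on $A$ belongs to $\mathcal A(A)$. If these functions separate the points of $A$, then $\Phi$ is the identity on $\mathcal W_p(A)$.*

*Proof.* Let $\bar c(x,y)$ be the infimum of $\sum c(x_i,x_{i+1})$ over finite chains in $A$ from $x$ to $y$. Let $\iota:A\to M$ be the map to the completed metric quotient of $(A,\bar c)$. Define $\bar T$ from $T$ on $\mathcal W_p(A)$ in the same way. Then
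$$\bar T(\mu,\nu)=W_1(\iota_\#\mu,\iota_\#\nu).$$
The right side is a pseudometric bounded by $T$, which gives "$\ge$". For finitely supported measures, "$\le$" follows by moving the atoms of a plan one at a time along chains. The general case follows by continuity.

So $\Phi$ induces an isometry of a dense subset of $\mathcal W_1(M)$. This extends to an isometry of $\mathcal W_1(M)$ that fixes the Dirac masses. Proposition 6 gives $\iota_\#\Phi\mu=\iota_\#\mu$.

Every $c$-Lipschitz function factors through $\iota$. If these functions separate points, then $\iota$ is a continuous injection between Polish spaces, so $\iota_\#$ is injective. ∎

## 5. Proof of Theorem B

**Lemma 8.** *Every bounded invariant set $A$ with more than one point contains an edge.*

*Proof.* Fix $a\in A$ and put $g=-Q_A(-c_a)$, so that $g(z)=\sup_{q\in A}[c(a,q)-c(z,q)]$. For $b\in A$, the functions $k_b=g+c_b-c(a,b)$ belong to $\mathcal A(A)$. They are nonnegative and uniformly bounded, and they vanish at $a$.

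We use the Borwein–Preiss variational principle [BZ, Theorem 2.5.2] in the following form. If $h$ is bounded and continuous on $A$ and the numbers $\varepsilon_n>0$ are summable, then there are $b_n\in A$ such that $h+\sum\varepsilon_nc_{b_n}$ has a unique minimizer.

Apply it to $h=-c_a+(\sum\varepsilon_n)g$, with $\sum\varepsilon_n$ small. We obtain
$$f=c_a-\sum_n\varepsilon_nk_{b_n}\in\mathcal A(A)$$
with $f\le c_a$, $f(a)=0$, and a unique maximizer $b$, where $f(b)>0$.

The function $-Q_A(-f)-f$ is nonnegative and vanishes at $a$ and $b$. Its zero set $A'$ is invariant, and $f$ is $c$-Lipschitz on $A'$. Applying Corollary 7 to $\min(|f|,|f-f(b)|)$ shows that
$$A''=\{z\in A':f(z)=0\}\cup\{b\}$$
is invariant. On $A''$, the function $c_a-c(a,b)f/f(b)$ is nonnegative and has zero set $\{a,b\}$. ∎

**Lemma 9.** *Suppose that $X$ is proper, and that some invariant set $A$ with more than one point contains no edge. Then $X$ splits a line.*

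*Proof.* On the finitely supported signed measures of mass zero on $X$, consider the symmetric form $\langle\omega,\omega'\rangle=-\frac12\iint c\,d\omega\,d\omega'$. Let $V$ be the quotient by its radical, and put $N(v)=\langle v,v\rangle$. This form may be indefinite.

The map $x\mapsto\delta_x-\delta_o$ embeds $X$ in $V$, with $c(x,y)=N(x-y)$. The functions $\pi_{xy}$ extend to affine functions that separate the points of $V$.

Call an admissible function $f$ *slow* if $|f|\le\varepsilon c_o+C_\varepsilon$ for every $\varepsilon>0$. By (1), each $\pi_{xy}$ is slow, and the transforms $Q_Z$ preserve slowness.

*Step 1: $A$ is convex in $V$, and the slow functions in $\mathcal A(A)$ are affine on $A$.*

Every coercive $f\in\mathcal A(A)$ has a compact invariant set of minimizers. By Lemma 8 this set is a single point.

Let $\mu$ be finitely supported in $A$. We claim that some $z\in A$ satisfies $f(z)\le f(\mu)$ for all coercive $f\in\mathcal A(A)$. By compactness, it suffices to treat finitely many $f_1,\dots,f_n$, normalized so that $f_i(\mu)=0$.

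Choose a convex combination $f$ of them whose minimum value $m$ is as large as possible. Then $m\le0$. Let $z$ minimize $f$, and let $z_s$ minimize $(1-s)f+sf_i$ for $0<s<1$. We have
$$(1-s)f(z_s)+sf_i(z_s)\le m\le f(z_s),$$
so $f_i(z_s)\le m$. Compactness and uniqueness give $z_s\to z$ as $s\to0$. Hence $f_i(z)\le0$, which proves the claim.

For slow $f\in\mathcal A(A)$, apply the claim to $\varepsilon c_o\pm f$ and let $\varepsilon\to0$. This gives $f(z)=f(\mu)$. Taking $f=\pi_{xy}$ identifies $z$ with the barycentre of $\mu$ in $V$, which completes Step 1.

*Step 2: translations.* By convexity there are $a\in A$ and $v\ne0$ with $a+Iv\subset A$, where $I=[-1,1]$. Let $Z$ be $A$ or $X$. For $x\in Z$ and slow $f\in\mathcal A(Z)$, put
$$g_f(t)=\min_{q\in Z}\,[N(q-x-tv)+f(q)].$$
Expanding the quadratic form gives
$$g_f(t)=Q_Z(\pi_{xa}+f)(a+tv)+2t\langle v,x-a\rangle .$$
The minimum is attained by coercivity and properness. By Step 1, $g_f$ is affine on $I$. Since $g_0(0)=0$ and $g_0(t)\le t^2N(v)$, we conclude that
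$$\min_{q\in Z}N(q-x-tv)=0\qquad(x\in Z,\ t\in I).\tag{11}$$

First take $Z=A$. Since $A$ is convex, every vector in the span of $A-A$ is a multiple of an element of $A-A$. So $N$ is positive definite on that span, and (11) gives $A+Iv\subset A$. Hence $A+\mathbb Rv=A$, and the argument above is valid with $I=\mathbb R$.

Now take $Z=X$ and $I=\mathbb R$. Fix $x\in X$, and let $M_t$ be the compact set of minimizers in (11). The right derivative of $\varepsilon\mapsto g_{\varepsilon f}(t)$ at $0$ is $\min_{M_t}f$. Hence $\min_{M_t}f$ and, likewise, $\max_{M_t}f$ are affine in $t$. Their difference has constant sign and vanishes at $t=0$, since $M_0=\{x\}$. So they coincide.

Letting $f$ range over the functions $\pi_{yy'}$, we find that $M_t=\{x+tu\}$ for some $u\in V$ with $N(u-v)=0$. For every $x'\in X$ and $t\in\mathbb R$, (11) gives
$$0\le N(x+tu-x'-tv)=c(x,x')+2t\langle x-x',u-v\rangle .$$
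Thus $u-v$ is orthogonal to all of $V$, so $u=v$.

We have shown that $X+\mathbb Rv=X$. Rescale $v$ so that $N(v)=1$, and put $X'=\{x\in X:\langle x,v\rangle=0\}$. Then $(s,x)\mapsto x+sv$ is the required splitting. ∎

**Proof of Theorem B.** A $p$-interval has a non-rigid Wasserstein space by [GTV1, GTV2].

Suppose that $X=\mathbb R\times X'$ splits a line. Push each $\mu$ forward by $(s,x)\mapsto(2\bar s_\mu-s,x)$, where $\bar s_\mu$ is the mean of the first coordinate. This involution preserves the cost of every plan, because $\mathbb E(2\mathbb ES-S)^2=\mathbb ES^2$ for every square-integrable $S$. It fixes the Dirac masses and is not the identity. So $\mathcal W_p(X)$ is not rigid.

Conversely, suppose that $X$ is not a $p$-interval and does not split a line. By Theorem A, any isometry $\Phi$ fixes the Dirac masses after composition with a push-forward. We must show that $\Phi$ is then the identity. For $p=1$ this is Proposition 6, so assume that $X$ is bounded or proper.

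Let $\Pi$ be the set of functions $\pi_{ab}$ with $\{a,b\}$ an edge. Each common level set of $\Pi$ is invariant and contains no edge. By Lemma 8 or Lemma 9, it is a single point. So $\Pi$ separates the points of $X$.

For a nonempty finite set $F\subset X$, consider the invariant set
$$A=\{z\in X:\pi(z)\in\pi(F)\text{ for all }\pi\in\Pi\}\supset F .$$
If $X$ is bounded, each $\pi\in\Pi$ is Lipschitz and takes finitely many values on $A$, so it is $c$-Lipschitz on $A$. If $X$ is proper, then $A$ is locally compact and totally disconnected. The indicator functions of its compact open subsets are then $c$-Lipschitz, and they separate points.

In both cases, Corollary 7 shows that $\Phi$ fixes every measure on $F$. By density, $\Phi$ is the identity. ∎
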